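\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbf R}
\newcommand{\mm}{\mathbf m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\ol}{\overline}
\newcommand{\sect}[1]{\bigskip\noindent{\bf #1}\par\nobreak\medskip}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1:}\ \itshape}{\par\medskip}
\newenvironment{pf}{\par\noindent{\it Proof.}\ }{\hfill$\square$\par\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf HARD LEFSCHETZ FOR ARBITRARY CONVEX FUNCTIONS ON A FAN}

\begin{quote}
{\bf Abstract.} Let $\psi_1,\dots,\psi_m$ be convex conewise linear functions on a complete fan $\Delta$, which need not be rational, simplicial or projective. We determine, in every degree, the rank and the kernel of multiplication by $\psi_1\cdots\psi_m$ on the combinatorial intersection cohomology of $\Delta$. The rank is given by a closed formula in the $g$-polynomials of the cones of $\Delta$ and of the faces of a Cayley polytope. We obtain a necessary and sufficient combinatorial condition for the hard Lefschetz property. The case of one strictly convex function is the theorem stated by Fieseler under a vanishing condition and proved by Karu; it is used in our proof. The description of the kernel extends to all degrees that of Shenfeld and van Handel for the Alexandrov--Fenchel inequality.
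\end{quote}

\sect{1. Minimal Extension Sheaves and Convex Functions}

We fix the notation, collect the known results that we need, and state the main theorem.

Let $\Delta$ be a fan in an $n$-dimensional real vector space $V$. Its open subsets are the subfans, and $o$ is the zero cone. For a cone $\tau$, we write $V_\tau$ for its span and $\tau^\vee\subset V_\tau^*$ for its dual. The images in $V/V_\tau$ of the cones $\rho\succeq\tau$ are denoted by $\rho/\tau$; they form the fan $\Delta/\tau$.

Let $A$ and $A_\tau$ be the rings of polynomials on $V$ and $V_\tau$, and $\cA$ the sheaf of conewise polynomial functions. For a graded $A$-module $M$ put $\ol M=M/\mm M$, where $\mm=A^{>0}$. For a sheaf $\cF$ of graded $\cA$-modules, $F_\Lambda$ is the module of sections over a subfan $\Lambda$, and $F_{(\Lambda,\Lambda')}$ consists of those vanishing on $\Lambda'$. We call $F_\tau$ the {\it stalk} and $F_{(\tau,\partial\tau)}$ the {\it costalk} at $\tau$.

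\noindent{\bf Warning:} Linear forms have degree $1$ here, so all degrees are half of those in [10]. Inequalities between polynomials are meant coefficientwise.

A sheaf $\cF$ is {\it semi-simple} if it is flabby and each $F_\tau$ is a finitely generated free $A_\tau$-module. The {\it minimal extension sheaf} $\cE$ is the semi-simple sheaf, unique up to isomorphism, with $E_o=\R$ and $E_{(\tau,\partial\tau)}\subset\mm E_\tau$ for $\tau\ne o$. Let $P_\Delta(t)$ be the Poincar\'e polynomial of $\ol E_\Delta$. For a complete fan we write $IH(\Delta)=\ol E_\Delta$. Finally, $g(G)$ is Stanley's toric $g$-polynomial of a polytope $G$. The same notation is used for the cone over $G$, and $g(o)=1$.

Statements i)--iii) below are due to Barthel, Brasselet, Fieseler and Kaup [2], [10] and to Bressler and Lunts [5], combined with Karu's theorem [13]. Statement iv) is due to Kalai (see the appendix of [3]), and v) to Stanley [18, \S8].

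\begin{stm}{Known Results}
\begin{itemize}
\item[i)] If $|\Delta|$ is convex and $n$-dimensional, then $E_\Delta$ is a free $A$-module and
$$P_\Delta=\sum_{\tau\in\Delta\setminus\partial\Delta}(t-1)^{n-\dim\tau}g(\tau).$$
\item[ii)] If $\Delta$ is complete, there are perfect pairings $IH^k(\Delta)\times IH^{n-k}(\Delta)\to\R$ for which all conewise linear functions are self-adjoint.
\item[iii)] The spaces $\ol E_\tau$ and $\ol E_{(\tau,\partial\tau)}$ have Poincar\'e polynomials $g(\tau)(t)$ and $t^{\dim\tau}g(\tau)(t^{-1})$. For $\tau\ne o$ one has $2\deg g(\tau)<\dim\tau$.
\item[iv)] The coefficients of $g(\tau)$ in degrees $0,\dots,\deg g(\tau)$ are positive, and $\deg g(\tau^\vee)=\deg g(\tau)$.
\item[v)] For $\rho\neq o$ one has $\sum_{\beta\preceq\rho}(-1)^{\dim\rho/\beta}\,g(\beta)\,g\big((\rho/\beta)^\vee\big)=0$.
\end{itemize}
\end{stm}

The Combinatorial Hard Lefschetz Theorem of [10] concerns one strictly convex function $\psi$ on a complete fan. Assuming the degree bound in iii), it says that $\psi$ is injective on $IH^k$ for $2k<n$, and it leads to the interpretation of $IH/\psi IH$ as a $g$-polynomial. Karu [13] removed the assumption. Products of strictly convex functions were treated by McMullen [16] for simplicial fans and by Cattani [6] in general.

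Without strict convexity the Lefschetz property may fail. A single convex function is governed by the decomposition theorem: see de Cataldo and Migliorini [8] for varieties, Karu [14] for fans, and Amini, Huh and Larson [1] for abstract Lefschetz modules. For products of base point free classes on smooth projective varieties, Hu and Xiao [11] gave a sufficient condition in terms of defects of semismallness. In degree one, the kernel of such a product describes the equality cases of the Alexandrov--Fenchel inequality. For polytopes it was determined by Shenfeld and van Handel [17]; see [12] for algebraic versions. To our knowledge, neither the kernel nor an exact criterion was known for arbitrary products in higher degrees.

Let $\Delta$ be complete, and let $\psi_1,\dots,\psi_m$, $m\ge1$, be convex functions on $V$ which are linear on each cone of $\Delta$. Put $[m]=\{1,\dots,m\}$, $\psi_I=\prod_{i\in I}\psi_i$ and $\Omega=\psi_{[m]}$. Each $\psi_i$ is the support function of a polytope $C_i\subset V^*$, of any dimension. For $\tau\in\Delta$, let $C_i^\tau$ be the face of $C_i$ consisting of the linear forms which agree with $\psi_i$ on $\tau$.

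\begin{stm}{Definition}
For $\tau\in\Delta$ and $\emptyset\ne I\subset[m]$, let
$$G_{\tau,I}=\operatorname{conv}\bigcup_{i\in I}C_i^\tau\times\{e_i\}\subset V^*\times\R^m$$
be the Cayley polytope of the faces $C_i^\tau$, $i\in I$. Put
$$d(\tau,I)=\dim\sum_{i\in I}C_i^\tau,\qquad a(\tau)=\dim\tau-\deg g(\tau),\qquad b(\tau,I)=d(\tau,I)-\deg g(G_{\tau,I}).$$
\end{stm}

Since $\dim G_{\tau,I}=d(\tau,I)+|I|-1$, statement iii) gives
\begin{equation}\label{b}
2\,b(\tau,I)>d(\tau,I)-|I|.
\end{equation}

\begin{stm}{Hard Lefschetz Theorem for Convex Functions}
Let $\Delta$ be any complete fan.
\begin{itemize}
\item[i)] The Poincar\'e polynomial of $IH(\Delta)/\Omega\, IH(\Delta)$ is
$$Q=\sum_{\tau\in\Delta}\ \sum_{\emptyset\ne I\subset[m]}(-1)^{d(\tau,I)+|I|-1}(t-1)^{n-\dim\tau-d(\tau,I)}\,g(\tau)\,g(G_{\tau,I}).$$
The dimension of the kernel of $\Omega$ on $IH^k(\Delta)$ is the coefficient of $t^{n-k}$ in $Q$.
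\item[ii)] For $0\le k\le n$, the map $\Omega$ is injective on $IH^k(\Delta)$ if and only if
$$k<a(\tau)+b(\tau,I)\qquad\text{for all }\tau\in\Delta\text{ and all }\emptyset\ne I\subset[m].$$
For $m=n-2k$, this condition is thus equivalent to the bijectivity of $\Omega\colon IH^k(\Delta)\to IH^{n-k}(\Delta)$.
\end{itemize}
\end{stm}

The proof occupies sections 2--4. Generators of the kernel are given in section 5.

\sect{2. Semi-simple Sheaves on Generalized Fans}

In this section we adapt some standard tools of [2], [5], [10] to cones which may contain lines.

A {\it generalized fan} is defined like a fan, without requiring its cones to be pointed. Its smallest cone is a linear subspace, which has empty boundary. The faces of a polyhedral cone form a generalized fan, and so do the normal cones of a polytope.

Let $\gamma$ be a cone of a generalized fan $\Phi$. The quotient $\Phi/\gamma$ is an ordinary fan. A choice of a complement to $V_\gamma$ identifies $A_\beta$ with $A_\gamma\otimes_\R A_{\beta/\gamma}$ for all $\beta\succeq\gamma$. The {\it simple sheaf} ${}_\gamma\cE$ has stalk $A_\gamma\otimes_\R E_{\beta/\gamma}$ at $\beta\succeq\gamma$, and stalk zero elsewhere. It is semi-simple, and for $\beta\neq\gamma$ its costalk at $\beta$ lies in $\mm$ times its stalk. If $\Phi$ is complete, its global sections modulo $\mm$ are $IH(\Phi/\gamma)$.

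\begin{stm}{Lifting Lemma}
Let $p\colon\cF\to\cF'$ be a morphism of sheaves of graded $\cA$-modules on $\Phi$ which is surjective on all costalks, with $\cF$ flabby. Let $\cG$ have free stalks, and let $h\colon\cG\to\cF'$ be a morphism. Then every lift of $h$ to $\cF$ over a subfan extends to a lift over $\Phi$. In particular (take $\cF'=0$), every morphism $\cG\to\cF$ defined over a subfan extends to $\Phi$.
\end{stm}

\begin{pf}
We add one cone $\gamma$ at a time. As $G_\gamma$ is free, it suffices to see that $F_\gamma$ surjects onto the fibre product of $F_{\partial\gamma}$ and $F'_\gamma$ over $F'_{\partial\gamma}$. Given a compatible pair $(s,s')$, extend $s$ to $\tilde s\in F_\gamma$. Then $s'-p(\tilde s)$ lies in the costalk of $\cF'$, so we can correct $\tilde s$ by an element of the costalk of $\cF$.
\end{pf}

\begin{stm}{Decomposition Theorem}
A semi-simple sheaf $\cF$ on $\Phi$ is isomorphic to $\bigoplus_\gamma L_\gamma\otimes_\R{}_\gamma\cE$, with finite dimensional graded vector spaces $L_\gamma$.
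\end{stm}

\begin{pf}
Take $\gamma$ minimal with $F_\gamma\ne0$, and put $\cG=\ol F_\gamma\otimes{}_\gamma\cE$. The two sheaves are isomorphic on the subfan of faces of $\gamma$. Extend this isomorphism and its inverse to morphisms $\cG\to\cF\to\cG$. For $\beta\succ\gamma$ we have $\ol G_\beta\cong\ol G_{\partial\beta}$. By induction on $\beta$ and Nakayama's lemma, the composite is therefore an automorphism of $\cG$. So $\cG$ splits off, and we repeat the argument with the complement.
\end{pf}

Suppose that a fan $\Sigma$ refines $\Phi$. Let $\pi(\tau)$ be the smallest cone of $\Phi$ containing $\tau\in\Sigma$, and let $\Sigma_\gamma$ be the subfan of $\Sigma$ with support $\gamma$. The direct image $\pi_*\cE$ is flabby and has stalks $E_{\Sigma_\gamma}$. These are free by the Known Result i), applied in $V_\gamma$. Hence $\pi_*\cE$ is semi-simple.

For the fan of faces of a cone, the next lemma is Kalai's monotonicity, proved by Braden and MacPherson [4]. The argument follows its version for fans in [5].

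\begin{stm}{Monotonicity Lemma}
For every fan $\Lambda$ and every $\tau\in\Lambda$, one has $P_\Lambda\ge g(\tau)\,P_{\Lambda/\tau}$. In particular, $g(\rho)\ge g(\tau)g(\rho/\tau)$ for $\tau\preceq\rho$. If $\Lambda$ is complete of dimension $r$, then $P_\Lambda\ge1+t+\dots+t^r$.
\end{stm}

\begin{pf}
Let $\cF$ be the sheaf on $\Lambda/\tau$ with stalk $E_\rho$ at $\rho/\tau$. The intersection of two cones containing $\tau$ again contains $\tau$. So a section of $\cF$ over an open set defines a section of $\cE$ over the subfan generated by the corresponding cones of $\Lambda$, and this extends to $\Lambda$. Thus $\cF$ is flabby and $E_\Lambda\to F_{\Lambda/\tau}$ is onto.

Write $A_\rho=A_\tau\otimes A_{\rho/\tau}$ as above. A basis of $V_\tau^*$ is a regular sequence on all stalks of $\cF$, and we divide by its elements one at a time. At each step we have a short exact sequence whose first two terms are flabby. So the quotient is flabby, and the map to it is onto on sections. The final quotient is a semi-simple sheaf on $\Lambda/\tau$ with stalk $\ol E_\tau$ at the zero cone. It therefore has $\ol E_\tau\otimes\cE$ as a direct summand, and $\ol E_\Lambda$ surjects onto $\ol E_\tau\otimes\ol E_{\Lambda/\tau}$.

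For the last claim, take $\tau$ of codimension $j$. By Poincar\'e duality, $t^j$ has coefficient $1$ in $P_{\Lambda/\tau}$.
\end{pf}

\sect{3. Relative and Absolute Cohomology of a Convex Fan}

We now compare the relative and the absolute sections of a fan with convex support.

Let $\Sigma$ be a fan in a vector space $W$, whose support is a convex cone $\sigma\ne W$ of full dimension. Then $\Sigma$ refines the generalized fan of faces of $\sigma$. We fix a decomposition
\begin{equation}\label{dec}
\pi_*\cE\cong\bigoplus_{\gamma\preceq\sigma}L_\gamma\otimes{}_\gamma\cE .
\end{equation}
The stalk and the costalk of $\pi_*\cE$ at $\sigma$ are $E_\Sigma$ and $E_{(\Sigma,\partial\Sigma)}$. Consider the natural map
$$\iota\colon\ol E_{(\Sigma,\partial\Sigma)}\longrightarrow\ol E_\Sigma .$$
It respects (\ref{dec}). It is bijective on the summand with $\gamma=\sigma$ and zero on all the others, so its image is $L_\sigma$.

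This description of $L_\sigma$ is known, see [14]. Its Poincar\'e polynomial is Stanley's local $h$-polynomial [18], [19], and part i) below is the usual inversion formula for it.

\begin{stm}{Proposition}
Let $Q_\Sigma$ be the Poincar\'e polynomial of the cokernel of $\iota$.
\begin{itemize}
\item[i)] We have
$$Q_\Sigma=\sum_{\tau\in\partial\Sigma}(-1)^{\dim\sigma/\pi(\tau)-1}(t-1)^{\dim\pi(\tau)-\dim\tau}\,g(\tau)\,g\big((\sigma/\pi(\tau))^\vee\big).$$
\item[ii)] The non-zero coefficients of $Q_\Sigma$ are exactly those in degrees $0,1,\dots,\mu$, where
$$\mu=\max_{\tau\in\partial\Sigma}\big(\deg g(\tau)+\dim\pi(\tau)-\dim\tau+\deg g(\sigma/\pi(\tau))\big).$$
\end{itemize}
\end{stm}

\begin{pf}
Let $\ell_\gamma\ge0$ be the Poincar\'e polynomial of $L_\gamma$. From (\ref{dec}) we get
\begin{equation}\label{PQ}
P_{\Sigma_\beta}=\sum_{\gamma\preceq\beta}\ell_\gamma\,g(\beta/\gamma),\qquad
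Q_\Sigma=P_\Sigma-\ell_\sigma=\sum_{\gamma\ne\sigma}\ell_\gamma\,g(\sigma/\gamma).
\end{equation}
The cones of $\Sigma_\beta\setminus\partial\Sigma_\beta$ are those with $\pi(\tau)=\beta$, so
\begin{equation}\label{LG}
P_{\Sigma_\beta}=\sum_{\pi(\tau)=\beta}(t-1)^{\dim\beta-\dim\tau}g(\tau).
\end{equation}

i) By the Known Result v), the first formula in (\ref{PQ}) inverts to
$$\ell_\sigma=\sum_{\beta\preceq\sigma}(-1)^{\dim\sigma/\beta}\,P_{\Sigma_\beta}\,g\big((\sigma/\beta)^\vee\big).$$
Subtract this from $P_\Sigma$ and insert (\ref{LG}).

ii) We have $0\le\ell_\gamma\le P_{\Sigma_\gamma}$. So (\ref{PQ}) and (\ref{LG}) give $\deg Q_\Sigma\le\mu$.

Conversely, let $\tau\in\partial\Sigma$ and $\beta=\pi(\tau)$. The fan $\Sigma_\beta/\tau$ is complete of dimension $r=\dim\beta-\dim\tau$. By (\ref{PQ}) and the Monotonicity Lemma,
$$Q_\Sigma\ \ge\ \sum_{\gamma\preceq\beta}\ell_\gamma\,g(\beta/\gamma)\,g(\sigma/\beta)\ =\ P_{\Sigma_\beta}\,g(\sigma/\beta)\ \ge\ g(\tau)\,(1+t+\dots+t^r)\,g(\sigma/\beta).$$
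By the Known Result iv), the last product has positive coefficients in all degrees up to its own. For a suitable $\tau$, that degree is $\mu$.
\end{pf}

\sect{4. Cayley Polytopes and Hard Lefschetz}

We prove the main theorem by applying section 3 to the joint epigraph of the functions $\psi_i$. For $m=1$ the epigraph is the cone used in [10]. Passing to a vector bundle of rank $m$ is the Cayley trick of Danilov and Khovanskii [9].

In $W=V\times\R^m$, with coordinates $(v,y)$, put $x_i=y_i-\psi_i(v)$ and
$$\sigma=\{x_1\ge0,\dots,x_m\ge0\}.$$
This cone is convex because the $\psi_i$ are. It is the support of the fan $\Sigma$ consisting of the cones
$$\tau_J=\{(v,y)\ ;\ v\in\tau,\ x_i\ge0\text{ for }i\in J,\ x_i=0\text{ for }i\notin J\},\qquad\tau\in\Delta,\ J\subset[m].$$
The boundary $\partial\Sigma$ is the union of the subfans $\Sigma^i=\{\tau_J\,;\,i\notin J\}$.

\begin{stm}{Lemma}
One has $E_\Sigma=E_\Delta[x_1,\dots,x_m]$ and $g(\tau_J)=g(\tau)$. The sections vanishing on $\Sigma^i$ are the multiples of $x_i$. Up to a shift of degrees by $m$ in its source, $\iota$ is the map $(-1)^m\Omega\colon IH(\Delta)\to IH(\Delta)$.
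\end{stm}

\begin{pf}
Consider the sheaf on $\Sigma$ with stalk $E_\tau[x_i\,;\,i\in J]$ at $\tau_J$. This stalk is free over $A_{\tau_J}=A_\tau[x_i\,;\,i\in J]$. Split a section over a subfan $U$ according to the monomials in the $x_i$. The coefficient of a monomial involving exactly the variables indexed by $S$ is an arbitrary section of $\cE$ over $\{\tau\,;\,\tau_S\in U\}$.

It follows that the sheaf is flabby, and that its costalk at $\tau_J$ is $\big(\prod_{i\in J}x_i\big)E_{(\tau,\partial\tau)}[x_i\,;\,i\in J]$. So it is the minimal extension sheaf of $\Sigma$, and the first assertions follow. In particular,
$$E_{(\Sigma,\partial\Sigma)}=x_1\cdots x_m\,E_\Sigma\cong E_\Sigma .$$
The linear forms on $W$ are spanned by $V^*$ and the $y_i=x_i+\psi_i$. Hence $\ol E_\Sigma=IH(\Delta)$, and $x_i$ acts on it as $-\psi_i$.
\end{pf}

\noindent{\it Proof of the Hard Lefschetz Theorem for Convex Functions.} By the lemma, the cokernel of $\Omega$ has Poincar\'e polynomial $Q_\Sigma$.

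The cones of $\partial\Sigma$ are the $\tau_J$ for which $I=[m]\setminus J$ is not empty. The cone $\sigma$ is defined by the linear inequalities $y_i-u(v)\ge0$, where $i\in[m]$ and $u\in C_i$. Such an inequality is an equality at a relative interior point of $\tau_J$ exactly when $i\in I$ and $u\in C_i^\tau$. Therefore $(\sigma/\pi(\tau_J))^\vee$ is linearly isomorphic to the cone over $G_{\tau,I}$. We obtain
$$\dim\sigma/\pi(\tau_J)=d(\tau,I)+|I|,\qquad\dim\pi(\tau_J)-\dim\tau_J=n-\dim\tau-d(\tau,I).$$
Part i) of the Proposition now reads $Q_\Sigma=Q$. By the Known Result iv), the number $\mu$ in part ii) is
$$\mu=n-\min_{\tau,I}\big(a(\tau)+b(\tau,I)\big).$$
By Poincar\'e duality, the kernel of $\Omega$ in degree $k$ is dual to its cokernel in degree $n-k$. For $0\le k\le n$, it thus vanishes if and only if $n-k>\mu$. Finally, $IH^k(\Delta)$ and $IH^{n-k}(\Delta)$ have the same dimension.\hfill$\square$

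\begin{stm}{Corollary 1}
The rank of $\Omega$ in each degree depends only on the face poset of $\Delta$ and, for each $i$, on the set of walls across which $\psi_i$ is linear.
\end{stm}

\begin{pf}
These data determine the maximal domains of linearity of $\psi_i$, which correspond to the vertices of $C_i$. A vertex lies in $C_i^\tau$ if and only if its domain contains $\tau$. The $G_{\tau,I}$ are all the non-empty faces of $G_{o,[m]}$, and we know their vertex sets. So we know their face lattices.
\end{pf}

From (\ref{b}) we get a condition which does not involve the polynomials $g(G_{\tau,I})$. For a simplicial cone, $a(\tau)=\dim\tau$, and for smooth projective toric varieties the condition is that of Hu and Xiao [11].

\begin{stm}{Corollary 2}
If $2a(\tau)+d(\tau,I)\ge|I|+2k$ for all $\tau$ and all $I\ne\emptyset$, then $\Omega$ is injective on $IH^k(\Delta)$.
\end{stm}

\noindent{\bf Examples:} i) The condition of Corollary 2 is not necessary. Let $\Delta$ be the product of the normal fan of an $r$-gon $C_1$ with the fan of $\mathbf P^2$. Let $\psi_1$ be the support function of $C_1$, let $\psi_2$ be strictly convex, and take $k=1$. The condition fails for the pair $(o,\{1\})$ and only for it. Since $g(C_1)=1+(r-3)t$, the theorem shows that $\psi_1\psi_2\colon IH^1\to IH^3$ is bijective exactly when $r=3$.

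ii) Convexity cannot be dropped. On $\mathbf P^2$ blown up in a fixed point, let $H$ be the class of a line and $D$ that of the exceptional curve. All functions $\psi=\alpha H+\beta D$ with $\alpha,\beta>0$ bend in the same direction across each given wall. But $\psi^2=\alpha^2-\beta^2$ vanishes for some of them and not for others.

\sect{5. The Lefschetz Kernel}

It remains to find the classes annihilated by $\Omega$. We first treat the case where the $\psi_i$ together are strictly convex.

\begin{stm}{Reduction Lemma}
Suppose that $\psi_1+\dots+\psi_m$ is strictly convex on $\Delta$. In all degrees $j<b(o,[m])$, and in particular for $2j\le n-m$, one has
$$\ker\Omega=\sum_{i=1}^m\ker\psi_{[m]\setminus\{i\}}.$$
\end{stm}

The statement for $2j\le n-m$ is of the same kind as the purity theorem of Cattani, Kaplan and Schmid [7] and of Kashiwara and Kawai [15], which suggested it. We give a direct proof.

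\begin{pf}
The inclusion $\supset$ is clear. For the converse, we use $\sigma$ and $\Sigma$ from section 4. The kernel of $\iota$ is spanned by the classes of the sections $x_1\cdots x_m\,w$, $w\in E_\Sigma$, which lie in one summand $L_\gamma\otimes{}_\gamma\cE$ of (\ref{dec}) with $\gamma\ne\sigma$. Such a section corresponds to $\ol w\in\ker\Omega$. We distinguish two cases.

Suppose that $x_i$ is not identically zero on $\gamma$, for some $i$. The function $x_i$ is concave and non-negative on $\sigma$. So its zero set $|\Sigma^i|$ is a union of faces of $\sigma$, none of which contains $\gamma$. Hence all sections of our summand vanish on $\Sigma^i$, and are multiples of $x_i$. The costalk of the summand at $\sigma$ lies in $\mm$ times its stalk, so
$$x_1\cdots x_m\,w\in x_i\,\mm E_\Sigma .$$
Cancelling $x_i$ and reducing modulo $\mm$ gives $\psi_{[m]\setminus\{i\}}\ol w=0$.

Otherwise, $\gamma$ lies in the graph $\{x_1=\dots=x_m=0\}$. By strict convexity, $\sigma$ is pointed and its faces in this graph are exactly the cones $\tau_\emptyset$. On these faces $\pi_*\cE={}_o\cE$, so the only summand which occurs is ${}_o\cE$, without a shift. By the Known Results iii) and iv), its costalk at $\sigma$ vanishes in degrees below $n+m-\deg g(G_{o,[m]})$. Thus $\deg w\ge b(o,[m])$.
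\end{pf}

Now let the $\psi_i$ be arbitrary convex functions again. For $I\ne\emptyset$, let $\Delta_I$ be the normal fan of $\sum_{i\in I}C_i$. It is a generalized fan refined by $\Delta$, and the $\psi_i$ with $i\in I$ are linear on its cones. Let $\pi\colon\Delta\to\Delta_I$ be the refinement map.

For $\tau\in\Delta$ and $\nu=\pi(\tau)$, the quotient $\Delta_{\tau,I}=\Delta_I/\nu$ is the normal fan of $\sum_{i\in I}C_i^\tau$. It has dimension $d(\tau,I)$. For $i\in I$, the function $\psi_i$ acts on $IH(\Delta_{\tau,I})$ as the support function of $C_i^\tau$. Using the Lifting Lemma, we choose two kinds of morphisms.

\begin{itemize}
\item {\it Gysin maps.} Fix homogeneous generators $z$ of the costalk $E_{(\tau,\partial\tau)}$. For each of them, extend $1\mapsto z$ to a morphism $f_{\tau,z}\colon{}_\tau\cE\to\cE$ of degree $\deg z\geq a(\tau)$.
\item {\it Pull-back maps.} Extend $1\in{}_\tau E_\tau$ to a section of ${}_\tau\cE$ of degree zero over the subfan $\Delta_\nu$ with support $\nu$. It vanishes on $\partial\Delta_\nu$. So there is a morphism $\varphi_{\tau,I}\colon{}_\nu\cE\to\pi_*({}_\tau\cE)$ on $\Delta_I$ sending $1\in{}_\nu E_\nu$ to this section.
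\end{itemize}
They induce maps
$$IH(\Delta_{\tau,I})\xrightarrow{\ \varphi_{\tau,I}\ }IH(\Delta/\tau)\xrightarrow{\ f_{\tau,z}\ }IH(\Delta),$$
which commute with $\psi_i$ for $i\in I$.

\begin{stm}{Kernel Theorem}
For any complete fan $\Delta$ and any such choices, the kernel of $\Omega$ on $IH(\Delta)$ is spanned by the classes $f_{\tau,z}\,\varphi_{\tau,I}(u)$, where
$$\tau\in\Delta,\quad\emptyset\ne I\subset[m],\quad u\in IH^j(\Delta_{\tau,I}),\quad\psi_I\,u=0,\quad j\ge b(\tau,I).$$
\end{stm}

By (\ref{b}), each such $u$ satisfies $2j+|I|>d(\tau,I)$. So it lies beyond the Lefschetz range of $\psi_I$ on its own fan $\Delta_{\tau,I}$.

\begin{pf}
Each listed class is killed by $\psi_I$, hence by $\Omega$. We show by induction on $|I|$ that $\ker\psi_I$ is spanned by the listed classes belonging to subsets of $I$. For $I=\emptyset$ the kernel is zero. For $I\ne\emptyset$, consider the morphism of sheaves on $\Delta_I$
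$$p=\sum_{\tau,z}\pi_*(f_{\tau,z})\circ\varphi_{\tau,I}\colon\ \bigoplus_{\tau,z}{}_{\pi(\tau)}\cE[-\deg z]\longrightarrow\pi_*\cE .$$

We claim that $p$ is surjective on the costalk at every $\nu\in\Delta_I$. This costalk consists of the sections of $\cE$ over $\Delta_\nu$ which vanish on all cones $\tau$ with $\pi(\tau)\ne\nu$. If $\pi(\tau)=\nu$, the image of the costalk of the source contains a section $s_{\tau,z}$ which equals $z$ on $\tau$ and vanishes on all cones not containing $\tau$.

Let $s$ be a non-zero element of the costalk, and let $\tau$ be a cone of least dimension on which it is non-zero. Then $\pi(\tau)=\nu$ and $s|_\tau\in E_{(\tau,\partial\tau)}$. Subtracting an $A_\nu$-linear combination of the $s_{\tau,z}$, we make $s$ vanish on $\tau$ while changing it only on cones containing $\tau$. After finitely many steps $s$ becomes zero, which proves the claim.

The sheaf $\pi_*\cE$ has free stalks. By the Lifting Lemma, $p$ therefore has a right inverse, and this commutes with the $\psi_i$, $i\in I$. So every homogeneous element of $\ker\psi_I\subset IH(\Delta)$ is a sum of classes $f_{\tau,z}\varphi_{\tau,I}(u)$, with $u$ homogeneous and $\psi_Iu=0$.

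If $\deg u\ge b(\tau,I)$, the class is in our list. Otherwise we apply the Reduction Lemma to $\Delta_{\tau,I}$, on which $\sum_{i\in I}\psi_i$ induces a strictly convex function. It writes $u$ as a sum of elements killed by the $\psi_{I\setminus\{i\}}$. Their images in $IH(\Delta)$ are killed by the same products, and the induction hypothesis applies.
\end{pf}

If $\Delta$ is simplicial, then $\cE=\cA$ and there is one Gysin map for each $\tau$. It is multiplication by $\chi_\tau=\prod_{\rho\preceq\tau}\chi_\rho$, where $\chi_\rho$ is a conewise linear function which is non-zero on the ray $\rho$ and on no other ray. We obtain:

\begin{stm}{Corollary 3}
For a complete simplicial fan, the kernel of $\Omega$ in degree $k$ is spanned by the classes $\chi_\tau\cdot\varphi_{\tau,I}(u)$, where
$$u\in IH^{k-\dim\tau}(\Delta_{\tau,I}),\qquad\psi_Iu=0,\qquad 2\dim\tau+d(\tau,I)<|I|+2k .$$
\end{stm}

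For $k=1$ this leaves two kinds of generators. The first are the $\chi_\rho$ with $d(\rho,I)<|I|$ for some $I$. The second are pulled back from the normal fan of a partial sum $\sum_{i\in I}C_i$ of dimension at most $|I|+1$. They correspond to the non-extreme normal directions and to the degenerate functions of Shenfeld and van Handel [17].

Suppose finally that $\Delta$ carries a strictly convex function $\psi_0$ and that $m=n-2k$. By the descent lemma of [7] (see [6], [14]), the Hodge--Riemann inequality
$$(-1)^k\langle w,\Omega w\rangle\ge0\qquad\text{for }w\in IH^k(\Delta)\text{ with }\psi_0\,\Omega\, w=0$$
holds, with equality exactly when $\Omega w=0$. The Kernel Theorem thus lists the equality cases of the mixed Hodge--Riemann inequalities for polytopes in all degrees.

Our results concern convex functions only. They do not decide whether $P_\Delta$ is unimodal for every complete fan, since such a fan may carry no convex conewise linear function other than the linear ones.

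\bigskip
\centerline{\bf References}

\begin{itemize}\setlength{\itemsep}{0pt}
\item[{[1]}] Amini O., Huh J., Larson M., A decomposition theorem for Lefschetz modules, preprint (2025).
\item[{[2]}] Barthel G., Brasselet J.-P., Fieseler K.-H., Kaup L., Combinatorial intersection cohomology for fans, T\^ohoku Math. J. 54 (2002), 1--41.
\item[{[3]}] Braden T., Remarks on the combinatorial intersection cohomology of fans, Pure Appl. Math. Q. 2 (2006), 1149--1186.
\item[{[4]}] Braden T., MacPherson R., Intersection homology of toric varieties and a conjecture of Kalai, Comment. Math. Helv. 74 (1999), 442--455.
\item[{[5]}] Bressler P., Lunts V., Intersection cohomology on nonrational polytopes, Compositio Math. 135 (2003), 245--278.
\item[{[6]}] Cattani E., Mixed Lefschetz theorems and Hodge--Riemann bilinear relations, Int. Math. Res. Not. (2008), rnn025.
\item[{[7]}] Cattani E., Kaplan A., Schmid W., $L^2$ and intersection cohomologies for a polarizable variation of Hodge structure, Invent. Math. 87 (1987), 217--252.
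\item[{[8]}] de Cataldo M., Migliorini L., The hard Lefschetz theorem and the topology of semismall maps, Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 759--772.
\item[{[9]}] Danilov V., Khovanskii A., Newton polyhedra and an algorithm for computing Hodge--Deligne numbers, Math. USSR Izv. 29 (1987), 279--298.
\item[{[10]}] Fieseler K.-H., Towards a combinatorial intersection cohomology for fans, arXiv:math/0002178.
\item[{[11]}] Hu J., Xiao J., Hard Lefschetz theorems for free line bundles, preprint (2023).
\item[{[12]}] Hu J., Xiao J., Numerical characterization of the hard Lefschetz classes of dimension two, preprint (2023).
\item[{[13]}] Karu K., Hard Lefschetz theorem for nonrational polytopes, Invent. Math. 157 (2004), 419--447.
\item[{[14]}] Karu K., Relative hard Lefschetz theorem for fans, Adv. Math. 347 (2019), 859--903.
\item[{[15]}] Kashiwara M., Kawai T., The Poincar\'e lemma for variations of polarized Hodge structure, Publ. RIMS 23 (1987), 345--407.
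\item[{[16]}] McMullen P., On simple polytopes, Invent. Math. 113 (1993), 419--444.
\item[{[17]}] Shenfeld Y., van Handel R., The extremals of the Alexandrov--Fenchel inequality for convex polytopes, Acta Math. 231 (2023), 89--204.
\item[{[18]}] Stanley R., Subdivisions and local $h$-vectors, J. Amer. Math. Soc. 5 (1992), 805--851.
\item[{[19]}] Tsang L.\,H., Filtrations on combinatorial intersection cohomology and invariants of subdivisions, arXiv:2205.03992.
\end{itemize}

\end{document}
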